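\documentclass[a4paper,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem-non}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Db}{D^b}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
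\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}

\title[Projective schemes as moduli of stable bundles]{Projective schemes as moduli of stable bundles on hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{stable sheaves, moduli spaces, Hilbert schemes of points, Murphy's law}

\begin{document}

\begin{abstract}
For a projective K3 surface $S$ of Picard number at least four and any $n\geqslant 2$, we prove that every connected projective scheme defined over $\Qbar$ is a connected component of a moduli space of semistable sheaves on $S^{[n]}$. The component consists entirely of slope stable vector bundles. If $S$ is itself defined over $\Qbar$, this determines exactly which schemes occur as components. In particular, the smooth components on a single hyperk\"ahler fourfold realize all deformation types of smooth projective varieties.
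\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Background}

Moduli spaces of stable sheaves on a K3 surface are smooth and holomorphic symplectic by a theorem of Mukai \cite{mukai}. For a primitive Mukai vector and a generic polarization, they are even deformation equivalent to Hilbert schemes of points; see \cite{yosh}. A basic problem is to decide how much of this survives when the surface is replaced by a hyperk\"ahler manifold $X$ of higher dimension: which schemes are connected components of moduli spaces of stable bundles on $X$?

For hyperholomorphic bundles, Verbitsky \cite{verb} showed that the smooth locus of the moduli space is again hyperk\"ahler. Other stable bundles arise as tautological bundles on Hilbert schemes \cite{wandel,stapleton}. Reede and Zhang \cite{rz1,rz2,rz3} found smooth components on Hilbert schemes and generalized Kummer varieties. These are holomorphic symplectic, although in the Kummer case they are not simply connected. Further components were constructed from exterior products of sheaves by O'Grady \cite{ogrady} and by Krug, Reede and Zhang \cite{krz}.

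In the opposite direction, Vakil \cite{vakil} deduced from Mn\"ev's theorem \cite{mnev} that moduli spaces of stable sheaves on projective varieties can have arbitrary singularities, and Payne \cite{payne} proved the same for toric vector bundles. These forms of Murphy's law are local, hold up to smooth factors, and do not concern hyperk\"ahler manifolds. Global statements are known in representation theory, such as Reineke's theorem that every projective variety is a quiver Grassmannian \cite{reineke}.

\subsection*{Main results}

We show that no analogue of Mukai's theorem holds for arbitrary stable bundles, in any dimension greater than two. By a moduli space of sheaves we always mean a projective moduli scheme of Gieseker semistable sheaves, with its natural scheme structure.

\begin{theorem-non}
Let $S$ be a projective K3 surface of Picard number at least $4$, let $n\geqslant 2$, and let $X=S^{[n]}$.
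\begin{enumerate}
\item (Theorem \ref{thm:main}) Let $Z$ be a connected projective scheme defined over $\Qbar$. Then there is an ample class $D$ on $X$ such that $Z$ is isomorphic to a connected component of a moduli space of $D$-semistable sheaves on $X$. All sheaves in this component are $\mu_D$-stable vector bundles.
\item (Corollary \ref{cor:classification}) If $S$ is defined over $\Qbar$, then no other schemes occur as connected components of moduli spaces of sheaves on $X$.
\item (Corollary \ref{cor:smooth}) Every smooth projective variety is deformation equivalent to a smooth connected component of a moduli space of slope stable vector bundles on $X$.
\end{enumerate}
\end{theorem-non}

The scheme $Z$ may be reducible or non-reduced. The theorem applies, for example, to the Hilbert square of the Fermat quartic. On this one fourfold, the smooth compact components have arbitrary dimension and Kodaira dimension, and realize all fundamental groups and Hodge diamonds of smooth projective varieties.

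The polarization and the Chern character depend on $Z$. We make no claim about K3 surfaces of smaller Picard number, or about hyperholomorphic bundles.

\subsection*{Sketch of proof}

The argument has three steps.

\textsc{Step 1.} We realize $Z$ as a component of a moduli space of stable configurations of subspaces with prescribed inclusions, and record the inclusions in a bipartite graph. (See Proposition \ref{prop:config} and Lemma \ref{lem:graph}.)

\textsc{Step 2.} We turn each configuration into an iterated extension of line bundles on $S^n$. Such extensions are described by commuting representations of Ext-quivers, one for each factor. On a K3 surface, Serre duality provides an opposite to every arrow, and this is the source of the symplectic form. On the product, the graph is designed so that commutation with the arrows of a second factor forces all unwanted arrows to vanish. The bundle then has exactly the same deformations as the configuration. (See Propositions \ref{prop:quiver} and \ref{prop:deform}.)

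\textsc{Step 3.} We pass to $S^{[n]}$ by the derived McKay correspondence. Following Stapleton \cite{stapleton}, we prove stability for a nef class by testing $\fS_n$-invariant subsheaves on $S^n$, and then move to a nearby ample class. (See Proposition \ref{prop:stable} and Theorem \ref{thm:main}.)

\subsection*{Structure of text}

Each step occupies one section. Unless another field is mentioned, we work over $\CC$.

\section{Configurations of Subspaces}

\subsection{Notations}

The letter $B$ always denotes a finite-dimensional local $\CC$-algebra, with maximal ideal $\fm$. A map of finite free $B$-modules which is injective (resp. surjective) modulo $\fm$ is split injective (resp. surjective). An inclusion between direct summands of the same rank in a finite free $B$-module is an equality. We use both facts without comment.

A \emph{pattern} is a finite set $T$ of \emph{labels} together with a subset $R\subset T\times T$ such that $(a,b)\in R$ implies $(b,a)\notin R$. A \emph{configuration} $K$ over $B$ consists of a finite free $B$-module $V$ and direct summands $K_a\subset V$ for $a\in T$, such that $K_a\subset K_b$ whenever $(a,b)\in R$. Isomorphisms of configurations preserve the labels. A \emph{family} of configurations over a scheme $Z$ is given by subbundles $\cK_a\subset V\otimes\cO_Z$ of constant ranks satisfying the same inclusions, where $V$ is a vector space. We write $K(z)$ for its pullback to a point $z\in Z(B)$.

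\begin{definition}
A family over $Z$ is \emph{complete} if the following hold for every $B$:
\begin{enumerate}
\item if $z,z'\in Z(B)$ and $K(z)\cong K(z')$, then $z=z'$;
\item every configuration over $B$ whose reduction modulo $\fm$ is isomorphic to a member of the family is isomorphic to $K(z)$ for some $z\in Z(B)$.
\end{enumerate}
\end{definition}

For subspaces $V'$ and $F$ of a vector space $V$, we set
$$ \delta(V',F)=\dim\frac{V'+F}{F}-\frac{\dim V'}{\dim V}\dim\frac{V}{F}. $$
Given positive integers $w=(w_a)_{a\in T}$, a configuration over $\CC$ is \emph{$w$-stable} if
$$ \sum_{a\in T}w_a\,\delta(V',K_a)>0\qquad\text{for all } 0\neq V'\subsetneq V. $$

\subsection{A complete family}

The next result combines the classical constructions of von Staudt, which also underlie \cite{mnev}, with a variant of the argument in \cite{reineke}.

\begin{proposition}\label{prop:config}
Let $Z$ be the complexification of a non-empty projective $\QQ$-scheme. There exist a pattern $(T,R)$, weights $w$, and a complete family of configurations over $Z$ all of whose members are $w$-stable. Moreover, there is a label $0\in T$ with $\cK_0=0$.
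\end{proposition}

\begin{proof}
After a Veronese embedding, $Z\subset\PP^{s-1}$ is cut out as a scheme by quadrics with rational coefficients, for some $s\geqslant 2$. Its diagonal image in $\PP^{s-1}\times\PP^{s-1}$ is therefore cut out by bilinear forms. In other words, there is a rational subspace $W$ of $V=\CC^s\otimes\CC^s$ such that, as a scheme,
\begin{equation}\label{eqn:Z}
Z=\{(\ell,\ell')\in\PP^{s-1}\times\PP^{s-1}\mid \ell\otimes\ell'\subset W\}.
\end{equation}
Let $e_1,\dots,e_s$ be the standard basis of $\CC^s$, and put $e_0=e_1+\dots+e_s$. Let $f_1,\dots,f_v$ be a rational basis of $V$, where $v=s^2\geqslant 4$, and put $f_0=f_1+\dots+f_v$. We call the lines $\langle f_0\rangle,\dots,\langle f_v\rangle$ the \emph{frame}.

Every rational subspace of $V$ arises from the frame by finitely many sums and intersections. Indeed, for distinct $i,j,k\geqslant 1$ we have
$$ \langle f_i+f_j+f_k\rangle=\langle f_i,f_j,f_k\rangle\cap\langle f_l\mid 0\leqslant l\leqslant v,\ l\neq i,j,k\rangle. $$
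Von Staudt's constructions in the plane $\PP\langle f_i,f_j,f_k\rangle$ then give $\langle f_i+cf_j\rangle$ for every $c\in\QQ$. A rational vector $\sum_{j\geqslant1} c_jf_j$ with $c_i=1$ spans the intersection, over $j\neq i$, of the hyperplanes $\langle f_i+c_jf_j\rangle+\langle f_l\mid l\neq 0,i,j\rangle$. Finally, a non-zero rational subspace is a sum of rational lines.

We choose a finite list of \emph{fixed subspaces} which starts with the frame, in which every later entry is the sum or the intersection of two earlier entries, and which contains $0$, $W$ and $\CC^s\otimes e_k$ for $0\leqslant k\leqslant s$. Each entry receives its own label. For every sum or intersection, we put the two corresponding inclusions in $R$. We add labels for the \emph{moving subspaces}
$$ \ell\otimes e_k\quad(0\leqslant k\leqslant s),\qquad \ell\otimes\CC^s,\qquad \ell\otimes\ell', $$
and we add to $R$ the inclusions
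$$ \ell\otimes e_k\subset\CC^s\otimes e_k,\quad \ell\otimes e_k\subset\ell\otimes\CC^s,\quad \ell\otimes\ell'\subset\ell\otimes\CC^s,\quad \ell\otimes\ell'\subset W. $$
This defines the pattern and the family.

We check completeness. An automorphism of $V\otimes B$ preserving each line of the frame is a scalar, which gives the first condition. For the second, take a configuration over $B$ lifting a member of the family. We can identify its underlying module with $V\otimes B$ so that its frame is the standard one. By induction along the list, the lift of each fixed subspace $F$ either contains $F\otimes B$ or is contained in it, and hence equals $F\otimes B$.

The lift of $\ell\otimes e_k$ is thus $\ell_k\otimes e_k$ for a direct summand $\ell_k\subset B^s$ of rank one. The lift of $\ell\otimes\CC^s$ must be $\bigoplus_{k\geqslant 1}\ell_k\otimes e_k$. As it contains $\ell_0\otimes e_0$, all $\ell_k$ are equal. The lift of $\ell\otimes\ell'$ is then of the form $\ell_0\otimes\ell_0'$ and lies in $W\otimes B$. By \eqref{eqn:Z}, the pair $(\ell_0,\ell_0')$ is the required point of $Z(B)$.

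It remains to choose the weights. A non-zero proper subspace $V'$ of dimension $v'$ contains at most $v'$ lines of the frame, so
$$ \sum_{i=0}^v\delta(V',\langle f_i\rangle)\geqslant\frac{(v+1)v'}{v}-v'\geqslant\frac1v. $$
Moreover $\delta(V',F)\geqslant -v$ for every $F$. It suffices to give weight $v^2|T|$ to the labels of the frame, and weight $1$ to all other labels.
\end{proof}

From now on we fix such a scheme $Z$ and such a family. After multiplying the weights by a common integer, we assume that $w_a\geqslant\max(7,|R|)$ for all $a$.

\subsection{The incidence graph}

We replace each label by many copies of itself, in the following way.

\begin{lemma}\label{lem:graph}
There is a finite simple bipartite graph with sides $I$ and $J$, with oriented edges and with vertices labelled by $T$, which has the following properties.
\begin{enumerate}
\item[(G1)] Each label $a$ occurs $w_a$ times on each side, and the vertices with label $a$ span a connected subgraph.
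\item[(G2)] For $a\neq b$, there is an edge whose tail has label $a$ and whose head has label $b$ if and only if $(a,b)\in R$.
\item[(G3)] Every vertex is the head of exactly two edges.
\item[(G4)] If $u\neq u'$ lie on the same side, then $u'$ has a neighbour which has the same label as $u'$ and is not adjacent to $u$.
\item[(G5)] For every vertex $u$, some vertex with label $0$ on the other side is not adjacent to $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ and $J$ be two copies of $\coprod_a\ZZ/w_a$. For each label, join $i\in I$ to the vertices $i+c\in J$ with the same label, for the four \emph{shifts} $c=0,1,3,5$. Orient the edges of shifts $0$ and $5$ towards $J$, and the others towards $I$. Next, for each $(a,b)\in R$ choose a vertex $j\in J$ with label $b$, using different vertices for different pairs. Replace the edge of shift $5$ with head $j$ by an edge with head $j$ whose tail is a vertex of $I$ with label $a$.

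The edges of shifts $0$ and $1$ form a cycle through all vertices with a given label, which proves (G1). Properties (G2) and (G3) hold by construction. Between the vertices of two different labels there is at most one edge. Hence any vertex has at most four neighbours with label $0$, and (G5) follows.

For (G4), suppose that $u$ is adjacent to both neighbours of $u'$ on the cycle. Then $u$ has the same label as $u'$, and it is joined to these two vertices by shifts which differ by $1$ modulo $w_a$. Since $w_a\geqslant 7$, the shifts are $0$ and $1$. This forces $u=u'$.
\end{proof}

For a configuration $K$ and a vertex $u$ with label $a$, we write $K_u=K_a$.

\section{Bundles on Products}

\subsection{Notations}

Let $S$ be a projective K3 surface of Picard number at least $4$, let $H$ be an ample divisor, and let $n\geqslant 2$. For a divisor $A$ on $S$, we denote by $\widetilde A$ the sum of its $n$ pullbacks to $S^n$. The assumption on the Picard number is used only in the following choice of line bundles.

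The lattice $H^\perp\subset\Pic(S)$ is negative definite of rank at least $3$. We choose $L\in H^\perp$ with $L^2\leqslant -6$, and a sublattice $\Pi$ of rank $2$ orthogonal to $H$ and $L$. For $0\neq x_0\in\Pi$, the conic $x^2=x_0^2$ in $\Pi\otimes\QQ$ has infinitely many rational points. Clearing denominators, we obtain $|I|$ distinct elements of $\Pi$ with the same square. We index them as $(x_i)_{i\in I}$ and also as $(x_j)_{j\in J}$, and set
$$ L_u=\cO_S(L+x_u)\qquad\text{for } u\in I\sqcup J. $$
These line bundles are non-trivial of $H$-degree zero, so $H^0(L_u)=H^2(L_u)=0$. By Riemann--Roch, the number
$$ m=h^1(L_u)=-\tfrac12(L^2+x_u^2)-2 $$
is positive and independent of $u$. Put $N_r=\cO_S(2(r-1)L)$ and
$$ \Sigma_1=\{\cO_S\}\cup\{L_i\}_{i\in I},\qquad \Sigma_2=\{N_2\}\cup\{N_2\otimes L_j\}_{j\in J},\qquad \Sigma_r=\{N_r\}\quad(3\leqslant r\leqslant n). $$
Intersecting with $L$ shows that the sets $\Sigma_r$ are pairwise disjoint. Let $\Sigma$ be the set of line bundles $F_1\boxtimes\dots\boxtimes F_n$ on $S^n$ with $F_r\in\Sigma_r$.

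\subsection{Extensions of line bundles}

Let $\Xi$ be a finite set of pairwise non-isomorphic line bundles of degree zero on a polarized smooth projective variety. We write $\langle\Xi\rangle$ for the category of sheaves having a finite filtration with factors in $\Xi$. Its objects are locally free and slope semistable of degree zero.

\begin{lemma}\label{lem:abelian}
If $M\in\langle\Xi\rangle$ and $F\subset M$ is a saturated subsheaf of degree zero, then $F$ and $M/F$ belong to $\langle\Xi\rangle$. The category $\langle\Xi\rangle$ is closed under kernels, cokernels and extensions, and its simple objects are the elements of $\Xi$.
\end{lemma}

\begin{proof}
A locally free subsheaf of degree zero in a torsion-free semistable sheaf of degree zero is saturated. Indeed, it agrees with its saturation in codimension one, and it is reflexive.

We prove the first claim by induction on the rank. Let $N\in\Xi$ be the first step of a filtration of $M$, and put $Q=M/F$. If $N\subset F$, we apply induction to $F/N\subset M/N$. Otherwise $N$ injects into $Q$, and $Q/N$ is torsion-free by the above observation. We then apply induction to $F\subset M/N$, whose quotient is $Q/N$.

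The image of a morphism in $\langle\Xi\rangle$ is torsion-free of degree zero. So the kernel and the image belong to $\langle\Xi\rangle$. The image is then locally free, hence saturated, and the cokernel belongs to $\langle\Xi\rangle$ as well. The remaining claims follow.
\end{proof}

We set $\cA=\langle\Sigma\rangle$, using the polarization $\widetilde H$. For $r=1,2$, let $Q_r$ be the Ext-quiver of $\Sigma_r$. It has one vertex for each element of $\Sigma_r$, and $\dim\Ext^1(F,F')$ arrows from $F$ to $F'$. We denote the vertex sets by $\{*\}\cup I$ and $\{*\}\cup J$, where $*$ stands for $\cO_S$ and $N_2$ respectively. There are no loops, because $H^1(\cO_S)=0$.

The first part of the next proposition is standard; compare \cite{toda}. We will not need to know the relations which appear in it.

\begin{proposition}\label{prop:quiver}
For $r=1,2$, there is a quotient $\Lambda_r$ of the completed path algebra of $Q_r$, by a closed ideal contained in the square of the arrow ideal, such that:
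\begin{enumerate}
\item $\langle\Sigma_r\rangle$ is equivalent to the category of finite-dimensional continuous $\Lambda_r$-modules;
\item $\cA$ is equivalent to the category of finite-dimensional vector spaces with commuting continuous actions of $\Lambda_1$ and $\Lambda_2$.
\end{enumerate}
Under these equivalences, $F_1\boxtimes F_2\boxtimes N_3\boxtimes\dots\boxtimes N_n$ corresponds to the tensor product of the modules of $F_1$ and $F_2$.
\end{proposition}

\begin{proof}
Suppose that $P=(P^k)_{k\geqslant 1}$ is an inverse system of surjections in a category $\langle\Xi\rangle$ such that
\begin{equation}\label{eqn:progen}
\varinjlim\Hom(P^k,F)=\CC,\qquad \varinjlim\Ext^1(P^k,F)=0\qquad\text{for all } F\in\Xi.
\end{equation}
Then $h_P=\varinjlim\Hom(P^k,-)$ is an exact faithful functor to finite-dimensional vector spaces. Such a functor identifies $\langle\Xi\rangle$ with the category of finite-dimensional continuous modules over its endomorphism algebra; see \cite[Chapter IV]{gabriel} or \cite[Theorem 1.10.1]{egno}. By Yoneda's lemma, this algebra is $\End(h_P)=\varprojlim h_P(P^k)$.

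For $1\leqslant r\leqslant n$, we put $P_r^1=\bigoplus_{F\in\Sigma_r}F$ and form successive universal extensions
$$ 0\longrightarrow\bigoplus_{F\in\Sigma_r}\Ext^1(P_r^k,F)^\vee\otimes F\longrightarrow P_r^{k+1}\longrightarrow P_r^k\longrightarrow 0. $$
For $F\in\Sigma_r$, the transition maps are bijective on $\Hom(-,F)$ and zero on $\Ext^1(-,F)$. So \eqref{eqn:progen} holds. The algebra $\Lambda_r=\End(h_{P_r})$ has one-dimensional simple modules, and their extension groups $\Ext^1$ are those of the corresponding sheaves. Lifting the primitive idempotents and a basis of the radical modulo its square gives the asserted presentation, and proves (1). For $r\geqslant 3$ we have $\Lambda_r=\CC$.

By the K\"unneth formula, $P^k=P_1^k\boxtimes\dots\boxtimes P_n^k$ satisfies \eqref{eqn:progen} for $\Sigma$, and
$$ h_P(F_1\boxtimes\dots\boxtimes F_n)=h_{P_1}(F_1)\otimes\dots\otimes h_{P_n}(F_n). $$
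The algebras $\Lambda_r$ act on $h_P$ through the respective factors, and these actions commute. Taking $F_r=P_r^k$ and passing to the limit identifies $\End(h_P)$ with the completed tensor product of the $\Lambda_r$. This proves (2) and the last claim.
\end{proof}

We identify an object $M\in\cA$ with its module $\bigoplus M_{ij}$, where $i\in\{*\}\cup I$ and $j\in\{*\}\cup J$. The dimension of $M_{ij}$ is the multiplicity of the corresponding line bundle in $M$. Arrows of $Q_1$ change the first index, and arrows of $Q_2$ change the second.

An object $M$ with an action of $B$ is called \emph{flat} if $-\otimes_BM$ is exact on finite $B$-modules, and its \emph{reduction} is $M/\fm M$. These tensor products are cokernels of matrices over $B$, so both notions are compatible with exact faithful $\CC$-linear functors. In particular, an object of $\cA$ with an action of $B$ is a flat sheaf on $S^n\times\Spec B$ if and only if all $M_{ij}$ are free $B$-modules.

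\subsection{Construction of a family}

We call an arrow of $Q_1$ or $Q_2$ a \emph{forward arrow} if it starts at $*$. For $u\in I\sqcup J$, let $E_u$ be the span of the arrows from $*$ to $u$, so that $\dim E_u=m$.

To a configuration $K$ over $B$ we associate $M=M(K)$ as follows. For $i\in I$ and $j\in J$, we put
$$ M_{**}=V,\qquad M_{i*}=(V/K_i)\otimes E_i,\qquad M_{*j}=(V/K_j)\otimes E_j, $$
and
$$ M_{ij}=\begin{cases}
\bigl(V/(K_i+K_j)\bigr)\otimes E_i\otimes E_j & \text{if $i$ and $j$ are adjacent},\\
0 & \text{otherwise}.
\end{cases} $$
A forward arrow $\alpha\in E_u$ acts by tensoring with $\alpha$ and projecting. All other arrows act by zero. The two actions commute, and all paths of length at least two in either quiver act by zero. Hence $M(K)$ is an object of $\cA$. By (G2), the sum $K_i+K_j$ equals $K_u$, where $u$ is the head of the edge. Therefore $M(K)$ is flat over $B$.

\begin{lemma}\label{lem:family}
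There is a vector bundle $\cF$ on $S^n\times Z$ whose pullback to any $z\in Z(B)$ is $M(K(z))$.
\end{lemma}

\begin{proof}
Let $F_1\in\langle\Sigma_1\rangle$ be the bundle corresponding to the module $\CC\oplus\bigoplus_iE_i$, on which the forward arrows act tautologically and the others by zero. Let $G_i\subset F_1$ be the subbundle corresponding to $E_i$. Define $F_2$ and $G_j\subset F_2$ in the same way. On $S\times S\times Z$, take the quotient of $F_1\boxtimes F_2\boxtimes(V\otimes\cO_Z)$ by the sum of the subsheaves
$$ G_i\boxtimes F_2\boxtimes\cK_i,\qquad F_1\boxtimes G_j\boxtimes\cK_j,\qquad G_i\boxtimes G_j\boxtimes(V\otimes\cO_Z), $$
where the last ones are taken only for non-adjacent $i$ and $j$. Let $\cF$ be the exterior product of this quotient with $N_3,\dots,N_n$. Cokernels commute with base change, so the pullback of $\cF$ to $z\in Z(B)$ is $M(K(z))$. As all these sheaves are flat, the local flatness criterion shows that $\cF$ is flat over $Z$. Its closed fibers are locally free, hence so is $\cF$.
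\end{proof}

\subsection{Deformations and subobjects}

The following is the central point of the proof.

\begin{proposition}\label{prop:deform}
Let $K$ be a member of the family over a closed point of $Z$.
\begin{enumerate}
\item Every flat object $M$ of $\cA$ over $B$ with reduction $M(K)$ is isomorphic to $M(K')$, for a configuration $K'$ over $B$ with reduction $K$.
\item Two configurations $K'$ and $K''$ over $B$ are isomorphic if and only if $M(K')$ and $M(K'')$ are isomorphic over $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $M$ be as in (1), and put $V'=M_{**}$. For $i\in I$ and $j\in J$, the forward arrows induce maps
\begin{equation}\label{eqn:onto}
\begin{aligned}
V'\otimes E_i&\longrightarrow M_{i*},&\qquad M_{i*}\otimes E_j&\longrightarrow M_{ij},\\
V'\otimes E_j&\longrightarrow M_{*j},&\qquad M_{*j}\otimes E_i&\longrightarrow M_{ij}.
\end{aligned}
\end{equation}
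They are surjective, because they are surjective modulo $\fm$.

We first show that all other arrows act by zero. Let $\alpha$ be an arrow of $Q_1$ from $i\in I$ to $i'\in\{*\}\cup I$. Since there are no loops, $i'\neq i$. We choose a vertex $j\in J$ which is not adjacent to $i$, as follows. If $i'\in I$, then by (G4) we take a neighbour of $i'$ with the same label as $i'$. If $i'=*$, then by (G5) we take a vertex with label $0$. Let $\beta$ be an arrow of $Q_2$ from $*$ to $j$. In both cases, the map
$$ \beta\colon M_{i'*}\longrightarrow M_{i'j} $$
is injective modulo $\fm$, and hence injective. On the other hand $M_{ij}=0$, so $\beta$ vanishes on $M_{i*}$. The relation $\beta\alpha=\alpha\beta$ now shows that $\alpha$ vanishes on $M_{i*}$. By commutativity and \eqref{eqn:onto}, it also vanishes on $M_{ij'}$ for every $j'\in J$. Exchanging the two sides gives the same conclusion for $Q_2$.

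Consequently $M$ is determined by $V'$, by the kernels $C_u\subset V'\otimes E_u$ of the maps in the left column of \eqref{eqn:onto}, and by the kernels of $V'\otimes E_i\otimes E_j\to M_{ij}$. All these kernels are direct summands. Consider an edge with head $u$ and tail $t$. The kernel belonging to this edge contains $C_u\otimes E_t$ and has the same rank, so the two are equal. It also contains $C_t\otimes E_u$. We obtain
\begin{equation}\label{eqn:kernels}
C_t\otimes E_u\subset C_u\otimes E_t\qquad\text{inside } V'\otimes E_t\otimes E_u.
\end{equation}
If $t$ and $u$ have the same label, then the ranks agree and \eqref{eqn:kernels} is an equality. In that case both sides are preserved by $\End(E_u)$ and by $\End(E_t)$. Hence $C_u$ is preserved by $\End(E_u)$, and $C_t$ by $\End(E_t)$.

By (G1), every vertex $u$ lies on such an edge. It follows that $C_u=K'_u\otimes E_u$ for a direct summand $K'_u\subset V'$. Now \eqref{eqn:kernels} says that $K'_t\subset K'_u$, with equality if the labels agree. By (G1) the module $K'_u$ depends only on the label of $u$, and by (G2) these modules form a configuration $K'$. We have $M\cong M(K')$, which proves (1).

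For (2), note that a configuration is recovered from its module as $M_{**}$ together with the kernels of the forward arrows on $M_{**}$.
\end{proof}

For $M\in\cA$, we write
$$ r_0(M)=\dim M_{**},\quad r_1(M)=\sum_{i\in I}\dim M_{i*}+\sum_{j\in J}\dim M_{*j},\quad r_2(M)=\sum_{i\in I,\,j\in J}\dim M_{ij}. $$
These numbers add up to the rank of $M$. If $M\neq 0$, we define its \emph{level} by
$$ \lev(M)=\frac{r_1(M)+2r_2(M)}{\rk M}. $$

\begin{proposition}\label{prop:level}
Let $M=M(K)$ for a member $K$ of the family over a closed point. Then $\lev(M')>\lev(M)$ for every non-zero proper subobject $M'\subset M$ in $\cA$.
\end{proposition}

\begin{proof}
Write $r_k=r_k(M)$, $r_k'=r_k(M')$ and $\lambda=\lev(M)$. We have $r_0>0$, and $r_1>0$ because $K_0=0$. Hence $0<\lambda<2$. We have to prove that
$$ \theta=-\lambda r_0'+(1-\lambda)r_1'+(2-\lambda)r_2' $$
is positive.

If an edge between $i$ and $j$ has head $i$, then $M_{i*}\otimes E_j\to M_{ij}$ is an isomorphism. If it has head $j$, then $M_{*j}\otimes E_i\to M_{ij}$ is an isomorphism. Summing over all edges and using (G3), we obtain
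$$ r_2=2mr_1,\qquad r_2'\geqslant 2mr_1'. $$
Put $c=1-\lambda+2m(2-\lambda)$. The definition of $\lambda$ gives $cr_1=\lambda r_0$, so $c>0$ and
\begin{equation}\label{eqn:theta}
\theta=c\Bigl(r_1'-\frac{r_0'}{r_0}r_1\Bigr)+(2-\lambda)(r_2'-2mr_1').
\end{equation}
Let $V'=M'_{**}$. Since $V$ generates $M$, we have $V'\neq V$.

\textsc{Case 1.} If $V'=0$, then both terms in \eqref{eqn:theta} are non-negative. They cannot both vanish, as $M'\neq 0$.

\textsc{Case 2.} If $V'\neq 0$, then we use that $M'$ contains the image of $V'\otimes E_u$ for every vertex $u$. By (G1) and the $w$-stability of $K$,
$$ r_1'-\frac{r_0'}{r_0}r_1\geqslant m\sum_{u\in I\sqcup J}\delta(V',K_u)=2m\sum_{a\in T}w_a\,\delta(V',K_a)>0. $$
So again $\theta>0$.
\end{proof}

\section{Bundles on Hilbert Schemes}

\subsection{The McKay correspondence}

Let $X=S^{[n]}$, and let $\widehat X$ be the reduced fiber product of $X$ and $S^n$ over the symmetric power $S^{(n)}$. We denote its projections by $q\colon\widehat X\to X$ and $p\colon\widehat X\to S^n$. By Haiman \cite{haiman}, the map $q$ is finite and flat of degree $n!$. By \cite{bkr,haiman}, in the form given in \cite[\S 2]{krug}, the functor
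$$ \Psi\colon\Db(\Coh^{\fS_n}(S^n))\longrightarrow\Db(X),\qquad F\longmapsto(q_*Lp^*F)^{\fS_n} $$
is an equivalence. For $M\in\cA$, let $\Ind(M)=\bigoplus_{\sigma\in\fS_n}\sigma^*M$ with its natural linearization, and put
$$ \Theta(M)=\Psi(\Ind(M))=q_*p^*M. $$
This is a vector bundle on $X$. For exterior products $M$, bundles of this kind appear in \cite{ogrady,krz}.

\begin{lemma}\label{lem:theta}
The functor $\Theta\colon\cA\to\Coh(X)$ is exact and fully faithful, and its essential image is closed under extensions.
\end{lemma}

\begin{proof}
Exactness holds because the objects of $\cA$ are locally free and $q$ is finite. For $M,M'\in\cA$, the equivalence $\Psi$ and adjunction give
$$ \Ext^k_X(\Theta(M),\Theta(M'))\cong\bigoplus_{\sigma\in\fS_n}\Ext^k_{S^n}(M,\sigma^*M'). $$
We claim that the summands with $\sigma\neq 1$ vanish for $k\leqslant 1$. It is enough to check this for $M,M'\in\Sigma$. The sets $\Sigma_r$ are disjoint and $\sigma$ moves at least two indices. So the factors of $M$ and $\sigma^*M'$ are non-isomorphic in at least two positions. There are no non-zero maps between non-isomorphic line bundles of degree zero, and the claim follows from the K\"unneth formula. Thus $\Theta$ is bijective on $\Hom$ and on $\Ext^1$.
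\end{proof}

Since $q$ is finite and flat, the sheaf
$$ \cE=(q\times 1_Z)_*(p\times 1_Z)^*\cF $$
is a vector bundle on $X\times Z$, and its pullback to $z\in Z(B)$ is $\cE_z=\Theta(M(K(z)))$.

\subsection{Stability of the family}

We will change the polarization twice. Openness of stability near a nef class was used for single bundles in \cite[Proposition 4.8]{stapleton}, and for families in \cite{rz2,rz3}. The following elementary form is sufficient here. For a nef class $A$ on a variety of dimension $d$, we write $\mu_A(F)=c_1(F)\cdot A^{d-1}/\rk F$.

\begin{lemma}\label{lem:perturb}
Let $Y$ be a smooth projective variety with a nef divisor $A$ and an ample divisor $A'$, and let $\mathcal G$ be a vector bundle of rank $r$ on $Y\times Z$. For all sufficiently small $\varepsilon>0$, the implication
$$ \mu_A(F)<\mu_A(\mathcal G_z)\quad\Longrightarrow\quad\mu_{A+\varepsilon A'}(F)<\mu_{A+\varepsilon A'}(\mathcal G_z) $$
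holds simultaneously for all closed points $z\in Z$ and all non-zero subsheaves $F\subset\mathcal G_z$.
\end{lemma}

\begin{proof}
Choose $c$ such that all $\mathcal G_z^\vee(cA')$ are globally generated. Then $F$ is a subsheaf of a direct sum of copies of $\cO_Y(cA')$, so $(\rk F)\,cA'-c_1(F)$ is effective. With $d=\dim Y$, it follows that the numbers
$$ a_k=\Bigl(\frac{c_1(F)}{\rk F}-\frac{c_1(\mathcal G_z)}{r}\Bigr)\cdot A^{d-1-k}\cdot(A')^k $$
have an upper bound independent of $z$ and $F$. If $a_0<0$, then $a_0\leqslant -1/r^2$ by integrality. The difference of the slopes for $A+\varepsilon A'$ is $\sum_k\binom{d-1}{k}\varepsilon^ka_k$, which is then negative once $\varepsilon$ is below a uniform bound.
\end{proof}

\begin{lemma}\label{lem:equivariant}
There is an ample divisor $H'$ on $S$ with the following property. For every closed point $z\in Z$ and every $\fS_n$-invariant subsheaf $F\subset\Ind(\cF_z)$ with $0<\rk F<\rk\Ind(\cF_z)$, we have
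$$ \mu_{\widetilde{H'}}(F)<\mu_{\widetilde{H'}}(\Ind(\cF_z)). $$
\end{lemma}

\begin{proof}
Choose $c$ such that $H_1=cH+L$ is ample. We take for $H'$ an integral multiple of $H+\varepsilon H_1$, where $\varepsilon>0$ is rational and small enough for Lemma \ref{lem:perturb}, applied to $\widetilde H$, $\widetilde{H_1}$ and $\Ind(\cF)$. Note that $H'\cdot c_1(L_u)=H'\cdot L$ is negative and independent of $u$.

We may assume that $F$ is saturated. Since $\Ind(\cF_z)$ is $\mu_{\widetilde H}$-semistable of degree zero, we have $\mu_{\widetilde H}(F)\leqslant 0$. If the inequality is strict, we are done by the choice of $\varepsilon$.

Suppose that $\mu_{\widetilde H}(F)=0$. By Lemma \ref{lem:abelian}, $F$ is a subobject of $\Ind(\cF_z)$ in the category $\langle\bigcup_\sigma\sigma^*\Sigma\rangle$. No two of the summands $\sigma^*\cF_z$ have a common simple factor, so $F$ is the direct sum of its intersections with them. By invariance, $F=\Ind(M')$ for a non-zero proper subobject $M'\subset\cF_z$ in $\cA$.

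The $\widetilde{H'}$-degree of a line bundle $F_1\boxtimes\dots\boxtimes F_n$ is a fixed positive multiple of $\sum_rH'\cdot c_1(F_r)$. Hence there are constants $a$ and $b>0$ such that
$$ \mu_{\widetilde{H'}}(\Ind(M))=a+b\,(H'\cdot L)\lev(M) $$
for all non-zero $M\in\cA$. The claim follows from Proposition \ref{prop:level}.
\end{proof}

\begin{proposition}\label{prop:stable}
There is an ample divisor $D$ on $X$ such that $\cE_z$ is $\mu_D$-stable for every closed point $z\in Z$.
\end{proposition}

\begin{proof}
We use the method of \cite[\S 1]{stapleton}. The divisor $\widetilde{H'}$ descends to an ample divisor on $S^{(n)}$. Let $D_0$ be its pullback to $X$, which is nef. Let $\iota\colon U\hookrightarrow S^n$ be the complement of the big diagonal, and let $\pi\colon U\to X$ be the natural map. It is an $\fS_n$-torsor over the complement of the exceptional divisor, and $\pi^*\cE_z=\Ind(\cF_z)|_U$.

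The big diagonal has codimension two. So for a subsheaf $G\subset\cE_z$, the sheaf $G'=\iota_*\pi^*G$ is an $\fS_n$-invariant coherent subsheaf of $\Ind(\cF_z)$ of the same rank as $G$. For $G=\cE_z$ it is the whole of $\Ind(\cF_z)$. The exceptional divisor has $D_0$-degree zero, and therefore
$$ n!\,c_1(G)\cdot D_0^{2n-1}=c_1(G')\cdot\widetilde{H'}^{\,2n-1}; $$
see \cite[Lemma 1.2]{stapleton}. By Lemma \ref{lem:equivariant}, all $\cE_z$ are $\mu_{D_0}$-stable. Applying Lemma \ref{lem:perturb} to $D_0$ and any ample divisor on $X$, with $\varepsilon$ rational, gives $D$.
\end{proof}

\subsection{A component of the moduli space}

The multiplicities of the simple factors of $\cF_z$ do not depend on the closed point $z$. Hence all $\cE_z$ have the same Chern character. Let $\cM$ be the moduli space of $D$-semistable sheaves on $X$ with this Chern character. By Proposition \ref{prop:stable}, the family $\cE$ defines a morphism
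\begin{equation}\label{eqn:classify}
f\colon Z\longrightarrow\cM,\qquad z\longmapsto[\cE_z].
\end{equation}

\begin{theorem}\label{thm:main}
The morphism \eqref{eqn:classify} is an isomorphism onto a union of connected components of $\cM$. Consequently, every connected projective scheme defined over $\Qbar$ is isomorphic to a connected component of a moduli space of sheaves on $X$, all of whose points are slope stable vector bundles.
\end{theorem}

\begin{proof}
If $\cE_z\cong\cE_{z'}$ for two closed points, then $K(z)\cong K(z')$ by Lemma \ref{lem:theta} and Proposition \ref{prop:deform}(2). The family is complete, so $z=z'$. Thus $f$ is injective on closed points.

Fix a closed point $z$. Since $\cE_z$ is stable, the completed local ring of $\cM$ at $f(z)$ pro-represents the deformation functor of $\cE_z$ by \cite[Theorem 4.5.1]{HL}. The automorphisms of $\cE_z$ are scalars, and they lift to every deformation. So the $B$-points of $\cM$ supported at $f(z)$ are the isomorphism classes of $B$-flat coherent sheaves on $X\times\Spec B$ whose reduction is isomorphic to $\cE_z$.

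As an $\cO_X$-module, such a sheaf is an iterated extension of copies of $\cE_z$. By Lemma \ref{lem:theta}, these classes therefore correspond bijectively to the classes of flat objects of $\cA$ over $B$ with reduction $M(K(z))$. By Proposition \ref{prop:deform}, the latter correspond to the classes of configurations over $B$ with reduction $K(z)$. By completeness, these are the $B$-points of $Z$ supported at $z$. Lemma \ref{lem:family} shows that the resulting bijection is the one induced by $f$.

Hence $f$ induces isomorphisms of completed local rings, and it is \'etale. Being injective on closed points, it is an open immersion. Its image is closed because $Z$ is projective. This proves the first claim.

Finally, let $Z'$ be a connected projective scheme defined over $\Qbar$. It has a projective model over a number field. Regard this model as a projective $\QQ$-scheme, and let $Z$ be its complexification. Then $Z$ is a disjoint union of Galois conjugates of $Z'$, one of which is $Z'$ itself. The second claim follows from the first.
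\end{proof}

\begin{corollary}\label{cor:classification}
Assume that $S$ is defined over $\Qbar$. A connected scheme is isomorphic to a connected component of a moduli space of sheaves on $S^{[n]}$ if and only if it is projective and can be defined over $\Qbar$.
\end{corollary}

\begin{proof}
One direction is Theorem \ref{thm:main}. For the other, $S^{[n]}$ and all of its ample classes are defined over $\Qbar$. The moduli spaces are projective, and in characteristic zero their construction commutes with extension of the base field. So they are defined over $\Qbar$, and the same holds for their connected components.
\end{proof}

\begin{corollary}\label{cor:smooth}
Every smooth complex projective variety is deformation equivalent to a smooth connected component of a moduli space of slope stable vector bundles on $S^{[n]}$.
\end{corollary}

\begin{proof}
By spreading out, the variety is a complex fiber of a smooth projective family with connected fibers over an irreducible $\Qbar$-variety. Apply Theorem \ref{thm:main} to the fiber over a $\Qbar$-point.
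\end{proof}

\end{document}
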